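\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\parskip=\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\dist}{dist}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\allowdisplaybreaks

\begin{document}

\title{The Schr\"odinger maximal function for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\in H^s(\R^n)$, $n\geq 2$. For almost every Euclidean metric, the
Schr\"odinger evolution of $f$ converges to $f$ almost everywhere as soon as
$s>\frac14$, and for $s\le\frac n2$ the divergence set then has dimension at most
$\max(n+1-4s,\,n-2s)$. Both statements are sharp, and they extend to fractional
and non-elliptic equations. We also determine exactly which linear families of
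metrics have generic exponent $\frac14$.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a real function, smooth on $\R^n\setminus\{0\}$ and positively
homogeneous of degree $a>1$. The equation $iu_t+P(D)u=0$ with datum $f$ has the
solution
\be\label{1.1}
u(x,t)=e^{itP(D)}f(x)=\lim_{N\to\infty}(2\pi)^{-n/2}
\int e^{i(x\cdot\xi+tP(\xi))}\chi(\xi/N)\hat f(\xi)\,d\xi .
\ee
Here $N$ runs over the powers of $2$, and $\chi$ is smooth, equal to $1$ for
$|\xi|\le\frac54$ and to $0$ for $|\xi|\ge\frac32$. The \emph{divergence set}
$E(f,P)$ is the complement of the set of $x$ at which \eqref{1.1} exists for all
small $t\geq0$ and $u(x,t)\to u(x,0)$ as $t\to0^+$. For $f\in H^s(\R^n)$,
Carleson \cite{C} asked when $E(f,P)$ has measure zero, and Sj\"ogren and
Sj\"olin \cite{S-S} began the study of its dimension.

Consider first $P(\xi)=|\xi|^2$. On the line the answer to Carleson's question is
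$s\ge\frac14$ \cite{C,D-K}, and for thirty years the same answer was expected in
every dimension. Bourgain refuted this in \cite{B1}, and showed in \cite{B2} that
$s\geq\frac n{2(n+1)}$ is necessary. Strict inequality suffices by
\cite{D-G-L,D-Z}, and the endpoint is treated in the preprints \cite{O}. The
largest possible dimension of $E(f,P)$ is $n-2s$ for $\frac n4\le s\le\frac n2$
\cite{BBCR}. In the plane it is $4-6s$ for $\frac13<s<\frac12$ \cite{Z-Z}. For
$n\ge3$ the upper bound of \cite{D-Z} and the lower bounds of \cite{L-R,E-P} do
not match.

The answer also depends on the symbol. For a nondegenerate indefinite quadratic
form the critical exponent is $\frac12$ \cite{R-V-V}. For $|\xi|^a$ the condition
$s>\frac n{2(n+1)}$ suffices \cite{C-K}, but it is not known to be necessary when
$a\ne2$ and $n\geq2$.

The examples that go beyond $\frac14$ are tuned to the symbol. We show that this
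is true of \emph{all} counterexamples: each of them is destroyed by almost every
linear change of variables. After such a change the exponent is $\frac14$ in every
dimension, and the dimension problem has a complete answer which does not depend
on $P$.

\begin{theorem}\label{T1}
Let $n\geq2$ and assume that $\det P''(\xi)\neq0$ for all $\xi\ne0$.

\noindent{\rm (i)} Let $\frac14<s\le\frac12$ and $f\in H^s(\R^n)$. Then
$|E(f,P\circ A)|=0$ for almost every $A\in GL_n(\R)$. The exceptional matrices
form a set of Hausdorff dimension at most $n^2-(4s-1)$.

\noindent{\rm (ii)} Let $\frac14\le s\le\frac n2$ and $f\in H^s(\R^n)$. Then for
almost every $A\in GL_n(\R)$,
\be\label{1.2}
\dim_H E(f,P\circ A)\le\max(n+1-4s,\ n-2s).
\ee

\noindent{\rm (iii)} If $s<\frac14$, there is $f\in H^s$ with
$|E(f,P\circ A)|>0$ for almost every $A$. If $\frac14\le s<\frac n2$, there is
$f\in H^s$ for which \eqref{1.2} is an equality for almost every $A$.
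\end{theorem}

The hypothesis covers $|\xi|^a$ for all $a>1$ and every nondegenerate quadratic
form. For the usual Laplacian, (i) says that if $f\in H^s(\R^n)$ and $s>\frac14$,
then
$$
\lim_{t\to0}e^{it\Delta}(f\circ A)=f\circ A\ \ \text{a.e.}
\qquad\text{for almost every }A\in GL_n(\R).
$$

One may ask how much the metric has to vary. Let $V$ be a linear space of real
quadratic forms on $\R^n$ containing a positive definite form, and write $Q(v,w)$
for the bilinear form of $Q$. Let $s(V)$ be the infimum of those $s$ such that
each $f\in H^s(\R^n)$ satisfies $|E(f,Q)|=0$ for almost every positive definite
$Q\in V$.

\begin{theorem}\label{T2}
Let $n\ge2$.

\noindent{\rm (i)} If there are nonzero $v,w\in\R^n$ with $Q(v,w)=0$ for all
$Q\in V$, then $s(V)\geq\frac13$. Otherwise $s(V)=\frac14$.

\noindent{\rm (ii)} Let $\R^n=\R^{d_1}\times\dots\times\R^{d_J}$ with $J\ge2$, and
let $V$ consist of the forms $\omega_1|\xi_1|^2+\dots+\omega_J|\xi_J|^2$,
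$\xi_i\in\R^{d_i}$. Then, with $d=\max d_i$,
$$
s(V)=\frac{d+1}{2(d+2)}.
$$
\end{theorem}

By (i), the two-dimensional case of Bourgain's example is the only obstruction to
the exponent $\frac14$, and no linear family has an exponent strictly between
$\frac14$ and $\frac13$. For instance, the Hankel forms $\sum h_{i+j}\xi_i\xi_j$
have exponent $\frac14$, because a product of nonzero polynomials is nonzero. The
diagonal forms have exponent $\frac13$ in every dimension. Part (ii) concerns $J$
free particles. With equal masses the critical exponent tends to $\frac12$ as $J$
grows. With generic masses it does not depend on $J$, and for particles in $\R^3$
it is $\frac25$.

These are results about generic metrics, and the exceptional set depends on $f$,
as it must by \cite{B2}. They do not settle the worst-case dimension problem for
a fixed metric when $n\ge3$. We also leave open almost everywhere convergence at
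the endpoints $s=\frac14$ and $s=s(V)$.

The closest precedent that we know is the work of Hofmann and Iosevich \cite{H-I},
who averaged over metrics in the distance set problem. In Section 2 we combine the
Whitney decomposition of \cite{T-V-V} with an $L^4$ argument of the type found in
\cite{H}. The parameters of the metric supply the oscillation that a single time
variable cannot provide when $n\geq2$. The hypothesis \eqref{2.1} plays the part of
transversality in projection theory \cite{P-S}. The examples of Section 3 adapt
those of \cite{D-K} and \cite{B2}, with a Galilean drift as in \cite{L-R} in place
of Gauss sums. Section 4 iterates a weighted inequality of Carbery, Iliopoulou and
Wang \cite{C-I-W}.

Throughout, $B_r$ is any ball of radius $r$, $\ve>0$ is arbitrarily small and $M$
is arbitrarily large. The spectrum of a function is the support of its Fourier
transform.

\section{An averaged estimate}

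Let $n\ge2$ and let $\Omega\subset\R^m$ be open. Let $P(\xi,\omega)$ be real and
smooth on $(\R^n\setminus\{0\})\times\Omega$, and homogeneous of degree $a>1$ in
$\xi$. We write $\nabla P$ and $P''$ for the gradient and Hessian in $\xi$, and
assume that
\be\label{2.1}
|P''(\xi,\omega)v\cdot w|+\big|\nabla_\omega\big(P''(\xi,\omega)v\cdot w\big)\big|>0
\qquad\text{for all }\xi,v,w\neq0,\ \omega\in\Omega .
\ee

\begin{proposition}\label{P3}
Let $0<\alpha\le n$, $0\le\beta\le1$ and
$$
\kappa=\max\Big(n-\alpha,\ \frac{n+1+\beta-\alpha}2\Big).
$$
Let $\nu$ be a measure on a compact set $\Omega_0\subset\Omega$ with
$\nu(B_r)\lesssim r^{m-\beta}$. Let $f\in L^2$ have spectrum in
$\{\frac N2\le|\xi|\le2N\}$, $N\geq2$. Then there is a Borel function $Z$ on
$\Omega_0$ such that
$$
\int Z\,d\nu\lesssim N^{\kappa+\ve}\|f\|_2^2
\qquad\text{and}\qquad
\int\sup_{0\le t\le1}|e^{itP(D,\omega)}f|^2\,d\mu\le Z(\omega)
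$$
for every $\omega\in\Omega_0$ and every measure $\mu$ supported in a unit ball and
satisfying $\mu(B_r)\le r^\alpha$ for all $r>0$.
\end{proposition}

It is essential that $Z$ does not depend on $\mu$, since the divergence set moves
with $\omega$.

\noindent\emph{Rescaling.} Write $f(x)=N^{n/2}h(Nx)$, and replace $\mu$ by
$N^\alpha$ times its image under $x\mapsto Nx$. The new measure is supported in a
ball of radius $N$ and still satisfies $\mu(B_r)\le r^\alpha$. We must bound
\be\label{2.2}
\int\sup_{0\le t\le N^a}|e^{itP(D,\omega)}h|^2\,d\mu
\ee
by a function of $\omega$ alone, whose $\nu$-integral is at most
$CN^{\gamma+\ve}\|h\|_2^2$, where
$$
\gamma=\kappa-(n-\alpha)=\max\Big(0,\ \frac{1+\alpha+\beta-n}2\Big).
$$
If $g$ has spectrum in a ball of radius $O(\sigma)$, then
$|g|^2\lesssim|g|^2*\sigma^n(1+\sigma|\cdot|)^{-n-1}$, and therefore
\be\label{2.3}
\int|g|^2\,d\mu\lesssim\sigma^{n-\alpha}\|g\|_2^2 .
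\ee
By \eqref{2.3} and Sobolev's inequality in $t$, the times $t\le\lambda_0$
contribute $O(\|h\|_2^2)$ to \eqref{2.2}, for any constant $\lambda_0$. The
remaining times fill $O(\log N)$ dyadic intervals. So we fix
$\lambda_0\le\lambda\le N^a$ and study, for $1\le t\le2$,
$$
F(x,z)=e^{i\lambda tP(D,\omega)}h(x),\qquad z=(t,\omega).
$$
Let $U\subset(0,\infty)\times\Omega$ be a compact neighbourhood of
$[1,2]\times\Omega_0$. After splitting $h$ into $O(1)$ pieces, we may assume that
its spectrum lies in a dyadic cube $B$ of side $\delta$ and centre $\xi_0$,
$|\xi_0|\sim1$. The small constant $\delta$ depends only on $P$ and $U$. The
constant $\lambda_0$ is large in terms of $\delta$ and $U$.

\noindent\emph{Decomposition.} Let $\sigma_0\in[\lambda^{-1/2},2\lambda^{-1/2})$ be
dyadic. The Whitney decomposition, stopped at scale $\sigma_0$, partitions
$B\times B$ into products $\tau\times\tau'$ of dyadic cubes of equal side
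$\sigma\in[\sigma_0,\delta]$. For each product, either
\be\label{2.4}
\sigma\le\dist(\tau,\tau')\lesssim\sigma,
\ee
or $\sigma=\sigma_0$ and $\dist(\tau,\tau')=0$. We write $\tau\sim\tau'$ for these
pairs; each $\tau$ has $O(1)$ partners. Put $\hat h_\tau=1_\tau\hat h$ and let
$F_\tau$ be the corresponding part of $F$. Then
\be\label{2.5}
|F|^2=\sum_\sigma\sum_{\tau\sim\tau'}F_\tau\overline{F_{\tau'}} .
\ee
Fix $\sigma$ and set
$$
\rho=\lambda\sigma,\qquad\text{so that}\qquad
\sigma^{-1}\le\lambda^{1/2}\le\rho\le\lambda .
$$
Let $\tau^*$ be the $\frac\sigma{10}$-neighbourhood of $\tau$ and $c_\tau$ its
centre. The hypothesis \eqref{2.1} is used only in the next lemma.

\begin{lemma}\label{L4}
Let $\tau\sim\tau'$, and let $g_1,g_2$ have spectra in $\tau^*$ and $(\tau')^*$
respectively. Put
$$
G_j(x,z)=\int e^{i(x\cdot\xi+\lambda tP(\xi,\omega))}b_j(\xi,z)\hat g_j(\xi)\,d\xi,
$$
where $b_j$ and each of its $z$-derivatives are $O(1)$ near $U$. Then
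$$
\int_U\int_{\R^n}|G_1G_2|^2\,dx\,dz\lesssim\rho^{-n}\|g_1\|_2^2\|g_2\|_2^2 .
$$
\end{lemma}

\begin{proof}
If $\sigma=\sigma_0$, use $\|G_1\|_\infty^2\lesssim\sigma^n\|g_1\|_2^2$,
Plancherel's theorem for $G_2$, and $\sigma_0\sim\rho^{-1}$.

Now assume \eqref{2.4}. Up to a constant, the Fourier transform in $x$ of $G_1G_2$
at the point $2\zeta$ is
$$
I_\zeta(z)=\int_S e^{i\lambda\Phi(z,v)}b_1(\zeta+v,z)b_2(\zeta-v,z)\,
\hat g_1(\zeta+v)\hat g_2(\zeta-v)\,dv,
$$
where
$$
\Phi(z,v)=t\big(P(\zeta+v,\omega)+P(\zeta-v,\omega)\big),\qquad
S=\{v:\zeta+v\in\tau^*,\ \zeta-v\in(\tau')^*\}.
$$
The set $S$ is convex and $|v|\sim\sigma$ on $S$. In particular
$|v+v'|\sim\sigma$ for $v,v'\in S$. With $v_s=v'+s(v-v')$ we have
\begin{align*}
\Phi(z,v)-\Phi(z,v')
&=t\int_0^1\!\int_{-1}^1P''(\zeta+rv_s,\omega)v_s\cdot(v-v')\,dr\,ds\\
&=tP''(\xi_0,\omega)(v+v')\cdot(v-v')+O(\delta\sigma|v-v'|),
\end{align*}
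and the error bound persists after any number of differentiations in $z$. By
\eqref{2.1} and compactness, the $z$-gradient of the main term has size
$\sim\sigma|v-v'|$. Hence, if $\delta$ is small, the function
$$
z\mapsto\frac{\Phi(z,v)-\Phi(z,v')}{\sigma|v-v'|}
$$
has bounded derivatives near $U$, and its gradient there is bounded below.

Majorize $1_U$ by a smooth cutoff, expand $|I_\zeta|^2$ and integrate by parts in
$z$. The resulting kernel in $(v,v')$ is $O((1+\rho|v-v'|)^{-n-1})$. Schur's test
gives
$$
\int_U|I_\zeta(z)|^2dz\lesssim\rho^{-n}\int|\hat g_1(\zeta+v)\hat g_2(\zeta-v)|^2dv .
$$
Integrate in $\zeta$ and apply Plancherel's theorem.
\end{proof}

\noindent\emph{Localization in space.} Take a Schwartz function $\psi$ with
spectrum in $B(0,\frac1{10})$ and $\sum_{y\in\Z^n}\psi(x-y)=1$. For $y\in\Z^n$ let
$h_{\tau,y}(x)=\psi(x/\rho-y)h_\tau(x)$, and let $F_{\tau,y}$ be its evolution. The
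spectrum of $h_{\tau,y}$ lies in $\tau^*$, and
\be\label{2.6}
\sum_{\tau}\sum_y\|h_{\tau,y}\|_2^2\lesssim\|h\|_2^2 .
\ee
By non-stationary phase, the kernel of $e^{i\lambda tP(D,\omega)}$, smoothly
localized to frequencies near $\tau^*$, is at most
$C_M\sigma^n(1+|x+\lambda t\nabla P(c_\tau,\omega)|/\rho)^{-M}$. Consequently
\be\label{2.7}
|F_{\tau,y}(x,z)|\lesssim\rho^{n/2}\|h\|_2
\Big(1+\frac{|x-\rho y+\lambda t\nabla P(c_\tau,\omega)|}\rho\Big)^{-M}.
\ee
Let $T=T_{\tau,y}(\omega)\subset\R^n$ be the $N^\ve\rho$-neighbourhood of the
segment
$$
\{\rho y-\lambda t\nabla P(c_\tau,\omega):1\le t\le2\}.
$$
For $\tau\sim\tau'$ we have
$\lambda|\nabla P(c_\tau,\omega)-\nabla P(c_{\tau'},\omega)|\lesssim\rho$. Thus
\eqref{2.7} gives
\be\label{2.8}
|F_\tau F_{\tau'}|\le\sum_{|y-y'|\lesssim N^\ve}1_{T_{\tau,y}(\omega)}\,
|F_{\tau,y}F_{\tau',y'}|+O(N^{-M}\|h\|_2^2).
\ee
The error is negligible, because the number of pairs and the mass of $\mu$ are
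$N^{O(1)}$. Put $\Lambda=\min(\lambda,N)$. If $\rho\le N$, the part of $T$ in the
support of $\mu$ is covered by $O(\Lambda/\rho)$ balls of radius $O(N^\ve\rho)$.
If $\rho>N$ we use the total mass of $\mu$. So
\be\label{2.9}
\mu(T)\lesssim N^{n\ve}\,\Theta,\qquad
\Theta=\begin{cases}\Lambda\rho^{\alpha-1}&\text{if }\rho\le N,\\
N^\alpha&\text{if }\rho>N.\end{cases}
\ee

\noindent\emph{The supremum in time.} Fix a term
$w=F_{\tau,y}\overline{F_{\tau',y'}}$. Its spectrum in $x$ lies in a ball of radius
$O(\sigma)$. It is unchanged if both factors $F_{\tau,y},F_{\tau',y'}$ are
multiplied by $e^{-i\lambda tP(c_\tau,\omega)}$. For $|\xi-c_\tau|\lesssim\sigma$,
all $z$-derivatives of $\lambda t(P(\xi,\omega)-P(c_\tau,\omega))$ are $O(\rho)$.
Hence $\rho^{-|k|}\partial_z^kw$ is a finite sum of products $G_1\overline{G_2}$,
with $G_1,G_2$ as in Lemma \ref{L4}. It follows that
$$
W(z)=\sum_{|k|\le m+1}\rho^{-2|k|}\|\partial_z^kw(\cdot,z)\|_2^2
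$$
satisfies $\int_UW\lesssim\rho^{-n}\|h_{\tau,y}\|_2^2\|h_{\tau',y'}\|_2^2$.

Tile $\R^m$ by cubes of side $1/\rho$, and let $q(\omega)$ be the cube containing
$\omega$. Apply Sobolev's inequality on cubes of side $1/\rho$ in the variable $z$,
and then \eqref{2.3}. For $\omega\in\Omega_0$ this yields
$$
\int\sup_{1\le t\le2}|w(x,t,\omega)|^2d\mu(x)\lesssim
Y(\omega):=\sigma^{n-\alpha}\rho^{m+1}\int_{[1,2]\times q(\omega)}W(z)\,dz .
$$
The function $Y$ does not depend on $\mu$. Each cube has $\nu$-measure
$O(\rho^{\beta-m})$, so
\be\label{2.10}
\int Y\,d\nu\lesssim\sigma^{n-\alpha}\rho^{1+\beta-n}
\|h_{\tau,y}\|_2^2\|h_{\tau',y'}\|_2^2 .
\ee
By the Cauchy--Schwarz inequality and \eqref{2.9},
\be\label{2.11}
\int_T\sup_{1\le t\le2}|w|\,d\mu\lesssim N^{n\ve}\big(\Theta\,Y(\omega)\big)^{1/2}.
\ee
If $\rho\le N$, then $\rho\le\Lambda\le\lambda$ and
$$
\Theta\,\sigma^{n-\alpha}\rho^{1+\beta-n}=\Lambda\,\rho^\beta\lambda^{\alpha-n}
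\le\Lambda^{1+\alpha+\beta-n}\le N^{2\gamma}.
$$
If $\rho>N$, the same quantity is at most $N^\alpha N^{1+\beta-n}\le N^{2\gamma}$,
because $1+\beta\le n$. In both cases \eqref{2.10} shows that the right side of
\eqref{2.11} has $\nu$-integral
$$
\lesssim N^{\gamma+n\ve}\|h_{\tau,y}\|_2\|h_{\tau',y'}\|_2 .
$$
We insert this in \eqref{2.8} and \eqref{2.5}, sum over $y,y'$ and $\tau\sim\tau'$
by \eqref{2.6}, and sum over the $O(\log^2N)$ pairs $(\sigma,\lambda)$. The total is
$O(N^{\gamma+C\ve}\|h\|_2^2)$. This proves Proposition \ref{P3}.

\noindent\emph{Divergence sets.} Let $f\in H^s$. For dyadic $N\geq2$ put
$f_N=(\chi(D/N)-\chi(2D/N))f$, and let
$$
E^*(\omega)=\Big\{x:\sum_N\sup_{0\le t\le1}|e^{itP(D,\omega)}f_N(x)|=\infty\Big\}.
$$
The condition $x\in E^*(\omega)$ is Borel in $(x,\omega)$. Off $E^*(\omega)$, the
limit \eqref{1.1} is uniform in $t\in[0,1]$, and hence continuous in $t$. So
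$E(f,P(\cdot,\omega))\subset E^*(\omega)$.

Let $Z_N$ be the function that Proposition \ref{P3} attaches to $f_N$. If
$2s>\kappa$, then $\sum_NZ_N(\omega)^{1/2}<\infty$ for $\nu$-almost every $\omega$.
For each such $\omega$ we have $\mu(E^*(\omega))=0$ for all admissible $\mu$ at once.

First let $\nu$ be Lebesgue measure and $\beta=0$. Then $2s>\kappa$ means that
$\alpha>\max(n+1-4s,n-2s)$. Frostman's lemma in $\R^n$ gives, for
$\frac14<s\le\frac n2$,
\be\label{2.12}
\dim_HE^*(\omega)\le\max(n+1-4s,\ n-2s)\qquad\text{for almost every }\omega\in\Omega .
\ee
For $s=\frac14$ this is trivial. Next let $\mu$ be a multiple of Lebesgue measure on
a unit ball, $\alpha=n$ and $\beta<4s-1$. Frostman's lemma in $\R^m$ gives, for
$\frac14<s\le\frac12$,
\be\label{2.13}
\dim_H\{\omega\in\Omega:|E^*(\omega)|>0\}\le m-(4s-1).
\ee

\noindent\emph{Verification of \eqref{2.1}.} For a linear family $\Omega=V$, the
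function in \eqref{2.1} is $Q\mapsto2Q(v,w)$. So \eqref{2.1} holds if no two nonzero
vectors are orthogonal for all $Q\in V$, and then $s(V)\le\frac14$.

For Theorem \ref{T1} we show that the function
$A\mapsto P''(A\xi)Av\cdot Aw$ has no critical point in $GL_n(\R)$. After renaming
$A\xi,Av,Aw$, it suffices to consider $A=I$. Suppose that $I$ is critical.
Differentiate in the directions $x\mapsto\ell(x)b$, where $b\in\R^n$ and $\ell$ is a
linear functional with $\ell(\xi)=0$. This gives
$$
P''(\xi)\big(\ell(v)w+\ell(w)v\big)=0,\qquad\text{so}\qquad \ell(v)w+\ell(w)v=0 .
$$
Applying $\ell$, we see that one of $\ell(v),\ell(w)$ vanishes, and then so does the
other. Hence $v$ and $w$ are multiples of $\xi$. By Euler's identity our function is
then a nonzero multiple of $P(A\xi)$. This has no critical point, since
$(a-1)\nabla P(\xi)=P''(\xi)\xi\neq0$, and we have a contradiction.

Parts (i) and (ii) of Theorem \ref{T1} now follow from \eqref{2.13} and \eqref{2.12}.

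\section{Two examples}

We need a single datum that diverges for many symbols at once. Suppose that for all
large dyadic $N$ we have a Schwartz function $g_N$, with spectrum in
$\{0.9N\le|\xi|\le1.1N\}$, such that
\be\label{3.1}
\|g_N\|_{H^s}\lesssim(\log N)^{-2}.
\ee
Choose $N_j\geq N_{j-1}^2$ so large that
$\log N_j\ge j\sum_{i<j}(\log N_i)\|\hat g_{N_i}\|_1$, and put
\be\label{3.2}
f=\sum_j(\log N_j)\,g_{N_j}\in H^s .
\ee
The truncations in \eqref{1.1} are partial sums of this series. Suppose that a symbol
$P$ and a point $x$ satisfy the following for large $N$, with constants that may
depend on $P$ and $x$.
\begin{enumerate}
\item[(a)] There is $t_N\sim N^{1-a}$ with $|e^{it_NP(D)}g_N(x)|\geq c>0$.
\item[(b)] $|e^{itP(D)}g_N(x)|\le C/N$ for all $t\ge CN^{1-a}$.
\end{enumerate}
By (b), $u(x,t)$ exists for each $t>0$. At $t=t_{N_j}$ the terms $i<j$ contribute
$o(\log N_j)$, and the terms $i>j$ contribute $O(1)$. So
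$|u(x,t_{N_j})|\to\infty$ by (a), and $x\in E(f,P)$.

\noindent\emph{Parallel beams.} Fix a Schwartz function $\vp\geq0$ on $\R^n$ with
$\vp(0)=1$ and spectrum in $B(0,\frac1{10})$, and write
$\vp_\delta=\delta^{-n}\vp(\cdot/\delta)$. Let $K\subset\{x_1=0\}$ be compact, and let
$K(\delta)$ be its $\delta$-neighbourhood in $\R^n$. Define
\be\label{3.3}
g_N(x)=e^{iNx_1}\,(1_{K(\delta)}*\vp_\delta)(x),\qquad\delta=N^{-1/2}.
\ee
Let $P$ be any symbol with $P(e_1)\ne0$, and put $r=tN^{a-1}$. Then
$$
|e^{itP(D)}g_N(x)|=\big|(1_{K(\delta)}*\tilde\vp_\delta)(x+r\nabla P(e_1))\big|,
$$
where $\tilde\vp$ has Fourier transform $e^{i\Psi}\hat\vp$ and
$$
\Psi(\eta)=r\delta^{-2}\big(P(e_1+\delta\eta)-P(e_1)-\delta\nabla P(e_1)\cdot\eta\big).
$$
On the support of $\hat\vp$, the function $\Psi$ and each of its derivatives are $O(r)$.

For $r\le1$ this gives $\|\tilde\vp-\vp\|_1\lesssim r$. On $K$ we have
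$1_{K(\delta)}*\vp_\delta\ge\int_{B(0,1)}\vp$. So if $r_0=r_0(P)$ is small, (a) holds
at every point of
$$
K_P=\{y-r\nabla P(e_1):y\in K,\ 0<r\le r_0\}.
$$
For large $r$, the point $x+r\nabla P(e_1)$ is at distance $\gtrsim r$ from
$K(\delta)$, while $|\tilde\vp(y)|\lesssim|y|^{-M}$ for $|y|\ge Cr$. This gives (b).
Thus $K_P\subset E(f,P)$, provided that \eqref{3.1} holds. Since
$\partial_1P(e_1)=aP(e_1)\neq0$, the set $K_P$ is the image of $K\times(0,r_0]$ under
an invertible linear map.

We have $\|g_N\|_{H^s}^2\lesssim N^{2s}|K(\delta)|$. For $s<\frac14$, take $K$ to be a
unit cube in the hyperplane. Then \eqref{3.1} holds and $|K_P|>0$.

For $\frac14\le s<\frac12$, let $b=n-4s\in(0,n-1]$. Take for $K$ a homogeneous Cantor
set which keeps about $2^{bi}i^{-4}$ dyadic cubes at stage $i$. Then
\be\label{3.4}
\dim_HK=b,\qquad|K(\delta)|\lesssim\delta^{n-b}\big(\log\tfrac1\delta\big)^{-4}.
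\ee
So \eqref{3.1} holds, and $\dim_HK_P\geq n+1-4s$.

For $\frac12\le s<\frac n2$, the singular set of the datum is already large enough, as
in \cite{Zu}. Take $K\subset\R^n$ satisfying \eqref{3.4} with $b=n-2s$, and use
\eqref{3.3} with $\delta=1/N$. Then \eqref{3.1} holds and $|g_N|\ge c$ on $K$. The
series \eqref{3.2} diverges on $K$, so $K\subset E(f,P)$ for every $P$.

In each case $f$ does not depend on the symbol. In Theorem \ref{T1} we have
$\nabla P\ne0$, so $P(Ae_1)\neq0$ for almost every $A$. This proves Theorem
\ref{T1}(iii). It also shows that $s(V)\ge\frac14$ for every $V$.

\noindent\emph{A beam times a lattice.} Let $e$ be a unit vector and let
$v_1,\dots,v_d$ be linearly independent. We consider all positive definite forms $Q$
such that
\be\label{3.5}
Q(e,v_i)=0\quad(1\le i\le d),\qquad Q\Big(\sum_iy_iv_i\Big)=q_1|y|^2\quad(y\in\R^d)
\ee
for some $q_1>0$, and we put $q_0=Q(e)$. Given $s<\frac{d+1}{2(d+2)}$, we construct
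one $f\in H^s$ with $|E(f,Q)|>0$ for all of them.

Let $\eta>0$ be small, and set
$$
H=N^{1-\frac1{2(d+2)}},\qquad L=\big\lfloor N^{\frac1{2(d+2)}-\eta}\big\rfloor,\qquad
\theta_i=\tfrac12(8L)^{-i}\quad(1\le i\le d).
$$
For $\ell\in\{0,\dots,L-1\}^d$ let $k_\ell=H\sum_i(\ell_i+\theta_i)v_i$, so that
$|k_\ell|\lesssim N^{1-\eta}$. Let $\vp$ be as above, and let $\phi$ be a function of
the same kind on $\R$. Define
$$
g_N(x)=e^{iNx\cdot e}\,\phi(N^{1/2}x\cdot e)\,\vp(x)\,L^{-d}\sum_\ell e^{ik_\ell\cdot x}.
$$
The terms have disjoint spectra, so $\|g_N\|_2^2\lesssim N^{-1/2}L^{-d}$. Since
$\frac14+\frac d{4(d+2)}=\frac{d+1}{2(d+2)}$, \eqref{3.1} holds for small $\eta$.

The frequencies of $g_N$ are $\xi=(N+N^{1/2}\lambda)e+k_\ell+\zeta$ with
$|\lambda|,|\zeta|\le1$. For $t=r/N$, \eqref{3.5} gives
$$
tQ(\xi)=rq_0N+2rq_0N^{1/2}\lambda+tq_1H^2|\ell+\theta|^2+O(r).
$$
Take $t=2\pi j/(q_1H^2)$ with $j$ a positive integer. The terms $|\ell|^2$ then drop
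out of the exponential, and we obtain
\be\label{3.6}
|e^{itQ(D)}g_N(x)|\ge\phi\big(N^{1/2}(x\cdot e+2rq_0)\big)\vp(x)
\prod_{i=1}^d\Big|\frac1L\sum_{\ell_i=0}^{L-1}e^{i\ell_iy_i}\Big|-Cr,
\ee
where $y_i=Hx\cdot v_i+2\pi j(8L)^{-i}$.

Let $x$ lie in the half-ball $|x|<c(Q)$, $x\cdot e<0$. Let $j_0$ be the integer for
which $r$ is closest to $-x\cdot e/(2q_0)$, and consider
$$
j=j_0+\sum_{i=1}^dj_i(8L)^{i-1},\qquad0\le j_i<8L .
$$
Modulo $2\pi$, the number $y_i$ depends only on $j_0,\dots,j_i$, and $j_i$ moves it in
steps of $\pi/(4L)$. Choosing $j_1,\dots,j_d$ in turn, we bring every $y_i$ within
$\pi/(4L)$ of $2\pi\Z$. The product in \eqref{3.6} is then at least $2^{-d/2}$.
Moreover
$$
|x\cdot e+2rq_0|\lesssim NL^dH^{-2}\le N^{-\frac12-d\eta},
$$
so the factor involving $\phi$ tends to $1$. This proves (a), if $c(Q)$ is small.

For $t\ge C/N$, the $\lambda$-derivative of $x\cdot\xi+tQ(\xi)$ is
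$\gtrsim N^{1/2}tN$. The second derivative is $O(tN)$ and the third vanishes.
Integration by parts in $\lambda$ gives (b). So $E(f,Q)$ contains the half-ball.

If $Q(v,w)=0$ for all $Q\in V$, take $d=1$, $e=v/|v|$ and $v_1=w$. This gives
$s(V)\geq\frac13$ and completes the proof of Theorem \ref{T2}(i). In Theorem
\ref{T2}(ii), let $v_1,\dots,v_d$ be an orthonormal basis of a largest factor and let
$e$ lie in another factor. This gives $s(V)\ge\frac{d+1}{2(d+2)}$.

\section{Several particles}

It remains to prove the upper bound in Theorem \ref{T2}(ii). We begin with one
particle. Let $R\geq2$, and take a real $\chi_0\in C_c^\infty((-1,1)^d)$ with
$\sum_{k\in\Z^d}\chi_0(\xi-k)^2=1$. For $T=(y,k)\in\Z^d\times\Z^d$ define
$$
\hat\vp_T(\xi)=(2\pi)^{-d/2}R^{d/4}e^{-iR^{1/2}y\cdot\xi}\chi_0(R^{1/2}\xi-k).
$$
Every $h\in L^2(\R^d)$ satisfies $h=\sum c_T\vp_T$ and $\|h\|_2^2=\sum|c_T|^2$, with
$c_T=\langle h,\vp_T\rangle$. We identify $T$ with the tube
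$$
\{(x,t):|t|\le R,\ |x-R^{1/2}y+2tR^{-1/2}k|\le R^{\frac12+\ve}\}.
$$
For $|t|\le R$, the function $e^{it|D|^2}\vp_T$ decays rapidly away from $T$. Let $T^*$
be the same tube with its radius multiplied by a large constant. Put
$$
p=\frac{2(d+2)}d,\qquad r=\frac{d+2}2,\qquad\text{so that}\qquad\frac2p+\frac1r=1 .
$$

We use the refined decoupling theorem \cite[Theorem 4.2]{GIOW}, which for these
packets reads as follows. Let $\mathbb W$ be a set of $W$ tubes meeting a ball of
radius $O(R)$, with $|k|\lesssim R^{1/2}$ and $|c_T|\sim c$. Let $Y$ be a union of
$R^{1/2}$-cubes in $\{|t|\le R\}$, each meeting at most $m$ of these tubes. Then
\be\label{4.1}
\Big\|\sum_{T\in\mathbb W}c_Te^{it|D|^2}\vp_T\Big\|_{L^p(Y)}^2
\lesssim R^{C\ve}\Big(\frac mW\Big)^{1/r}Wc^2 .
\ee
The following consequence is essentially in \cite{C-I-W}. We include the short
deduction, because we need a form that can be iterated.

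\begin{lemma}\label{L5}
Let $h\in L^2(\R^d)$ have spectrum in $B(0,3)$, and let $R^{-1}\le w\le1$ on
$\R^{d+1}$. Then
$$
\int_{\R^d\times[-R,R]}|e^{it|D|^2}h|^2w\lesssim R^{1+C\ve}
\sum_T\Big(\frac1{|T^*|}\int_{T^*}w^r\Big)^{1/r}|\langle h,\vp_T\rangle|^2 .
$$
\end{lemma}

\begin{proof}
The right side is at least $\|h\|_2^2$, so it absorbs the tails of the packets. Each
tube meets $O(1)$ cubes in a tiling by $R$-cubes. It therefore suffices to integrate
over one such cube, keeping only the $R^{O(1)}$ tubes that meet it. Coefficients
smaller than $R^{-M}$ times the largest one may be discarded. The remaining tubes fall
into $O(\log^2R)$ classes $\mathbb W$, on each of which $|c_T|\sim c$ and
$|T^*|^{-1}\int_{T^*}w^r\sim b$.

Fix a class, with $W$ tubes. For dyadic $m$, let $Y_m$ be the union of the
$R^{1/2}$-cubes that meet $\sim m$ of them. Then
$$
\int_{Y_m}w^r\lesssim\frac1m\sum_{T\in\mathbb W}\int_{T^*}w^r
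\lesssim\frac Wm\,b\,R^{r+C\ve}.
$$
By H\"older's inequality and \eqref{4.1}, the class contributes at most
$CR^{1+C\ve}b^{1/r}Wc^2$ on $Y_m$. Now sum over $m$ and over the classes.
\end{proof}

By H\"older's inequality, the lemma stays true with the same $r$ in every dimension
$d_i\le d$. We now give each particle its own time. For $h\in L^2(\R^n)$ with spectrum
in $B(0,3)$, put
$$
F(x,\tau)=e^{i(\tau_1|D_1|^2+\dots+\tau_J|D_J|^2)}h(x),\qquad\tau\in\R^J .
$$
Let $w$ be a weight on $\R^{n+J}$ such that
\be\label{4.2}
0\le w\lesssim1,\qquad\int_{B_\rho}w\lesssim\rho^{n+J-1}\quad(\rho\geq1).
\ee
We claim that
\be\label{4.3}
\int_{\R^n\times[-R,R]^J}|F|^2w\lesssim R^{J-\frac1{d+2}+C\ve}\|h\|_2^2 .
\ee
To see this, normalize $w\le1$ and replace it by $\max(w,R^{-1})$. The new weight has
average $O(R^{-1/2})$ on every ball of radius $R^{1/2}$.

Apply Lemma \ref{L5} in $(x_1,\tau_1)$, with the other variables fixed. For each $T_1$,
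the coefficient of $\vp_{T_1}$ is a function of the same form as $F$ in the remaining
variables. It is integrated against the weight $(|T_1^*|^{-1}\int_{T_1^*}w^r)^{1/r}$,
which again takes values in $[R^{-1},1]$. So the lemma can be applied to the second
particle, and so on. After $J$ steps, the left side of \eqref{4.3} is bounded by
$$
CR^{J+C\ve}\sum_{T_1,\dots,T_J}
\Big(\frac1{\prod|T_i^*|}\int_{T_1^*\times\dots\times T_J^*}w^r\Big)^{1/r}
|\langle h,\vp_{T_1}\otimes\dots\otimes\vp_{T_J}\rangle|^2 .
$$
A product of tubes is covered by $R^{1/2}$-balls of comparable total volume, and
$w^r\le w$. Hence each bracket is $O(R^{-1/2})$, and \eqref{4.3} follows.

Now let $h$ have spectrum in $\{\frac12\le|\xi|\le2\}$, and let
$\Omega_0\subset(0,\infty)^J$ be compact. After the rescaling of Section 2, the
estimate we need is
\be\label{4.4}
\int_{\Omega_0}\int_{|x|\le N}\sup_{0\le t\le N^2}|F(x,t\omega)|^2\,dx\,d\omega
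\lesssim N^{\frac{d+1}{d+2}+C\ve}\|h\|_2^2 .
\ee
Indeed, if $f\in H^s$ and $s>\frac{d+1}{2(d+2)}$, then \eqref{4.4}, translation
invariance and summation over $N$ give $|E^*(\omega)|=0$ for almost every $\omega$.

The times $t\le2$ are harmless, as before. So we restrict to $R\le t\le2R$, where
$2\le R\le N^2$ is dyadic, and linearize the supremum by a measurable function
$t(x,\omega)$. Let $\mathfrak m$ be the image of $dx\,d\omega$ on
$\{|x|\le N\}\times\Omega_0$ under $(x,\omega)\mapsto(x,t(x,\omega)\omega)$. If
$t(x,\omega)\omega$ lies in a given ball of radius $\rho$, then $\omega$ lies in a
fixed cone of aperture $O(\rho/R)$. Therefore
$$
\mathfrak m(B_\rho)\lesssim\rho^n(\rho/R)^{J-1},
$$
and the weight $w=R^{J-1}\mathfrak m*(1+|\cdot|)^{-M}$ satisfies \eqref{4.2}. The
function $F$ has bounded spectrum in $\R^{n+J}$, and $w$ decays rapidly away from the
support of $\mathfrak m$. Hence
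\be\label{4.5}
\int|F|^2d\mathfrak m\lesssim R^{1-J}\int_{|x|\le2N,\ |\tau|\le CR}|F|^2w+\|h\|_2^2 .
\ee
If $R\le N$, then \eqref{4.3} bounds this by $CR^{1-\frac1{d+2}+C\ve}\|h\|_2^2$, as
required.

Let $R>N$. Cover $\{|\tau|\le CR\}$ by disjoint cubes $q$ of side $N$. For any
$\tau_q\in q$, let
$$
h_q=\chi(D/2)\big[1_{\{|x|\le N^{1+\ve}\}}F(\cdot,\tau_q)\big].
$$
Bounded frequencies travel at bounded speed. So, by non-stationary phase, $F$ agrees on
$\{|x|\le2N\}\times q$ with the evolution of $h_q$ from time $\tau_q$, up to
$O(N^{-M}\|h\|_2)$. Apply \eqref{4.3} at scale $N$ to $h_q$, average over
$\tau_q\in q$, and sum over $q$. The right side of \eqref{4.5} is then at most a
constant times
\be\label{4.6}
R^{1-J}N^{-\frac1{d+2}+C\ve}\int_{|x|\le N^{1+\ve},\ |\tau|\lesssim R}|F|^2+\|h\|_2^2 .
\ee

Split $h$ into $n$ pieces, on the spectrum of each of which one scalar coordinate of
$\xi$ has modulus $\gtrsim1$. Suppose that this coordinate belongs to the $i$th
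particle, and fix the corresponding coordinate of $x$. Apply Plancherel's theorem in
$\tau_i$ and in the other $n-1$ coordinates of $x$. This is the usual local smoothing
argument, and it bounds the integral of $|F|^2$ in those variables by $C\|h\|_2^2$. So
the integral in \eqref{4.6} is $O(N^{1+\ve}R^{J-1}\|h\|_2^2)$. This proves \eqref{4.4}
and completes the proof of Theorem \ref{T2}.

\end{document}
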